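\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cC{\mathcal C}
\def\cL{\mathcal L}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\e}{\mathop{\mathbf{e}}\nolimits}
\renewcommand{\labelenumi}{\alph{enumi})}

\begin{document}
\title{Triangle discrepancy and shifted windows of a rotation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We give a closed formula for $N$ points in a square whose discrepancy with respect
to half-planes, rotated rectangles and triangles is $N^{1/4+o(1)}$, which is the
optimal exponent. The formula contains a rotation angle, and the bound for triangles
holds if and only if this angle has irrationality exponent two.
\end{abstract}
\maketitle

In numerical integration and in image sampling \cite{DEM}, the area of a region is
estimated by counting the points of a fixed pattern which fall into it. For
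rectangles parallel to the axes, optimal patterns are given by simple formulas. For
straight edges in arbitrary directions the optimal exponent of the error is known,
but the patterns which attain it come from probabilistic or colouring arguments.
This note gives a formula for them.

Let $X$ be a set of $N$ points, counted with multiplicity, and let $\mu$ be a
probability measure on the plane. Unless stated otherwise, $\mu$ is the area on
$[0,1]^2$. Put
$$
D(X;K)=\bigl|\mathrm{Card}(X\cap K)-N\mu(K)\bigr|,\qquad D(X)=\sup_T D(X;T),
$$
where $T$ runs over all triangles in $\R^2$. We call $D(X)$ the {\it triangle
discrepancy}. It bounds $D(X;K)$ for half-planes $K$, and up to a factor $O(k)$ for
convex $k$-gons, whichever parts of the boundary are included.

Roth asked how small the discrepancy for half-planes can be when $\mu$ is uniform on
a disc. Beck \cite{Be83} and Alexander \cite{Al} answered this {\it disc segment
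problem}, and by \cite{Al} the discrepancy is always $\gg N^{1/4}$, in the square as
well. Beck's random sets give $N^{1/4}\sqrt{\log N}$ for rotated rectangles
\cite{Be87}, and Matou\v sek \cite{Ma} reached $O(N^{1/4})$ for half-planes by
partial colouring. Such arguments can be turned into search algorithms
(see \cite{Ch}), but they give no formula.

The published bounds for explicit sets are much weaker. Fibonacci lattices and
digital nets satisfy $O(N^{1/2})$ for all convex sets \cite{ABD}, and no lattice does
better \cite{PS}. Moreover, an estimate which covers all convex sets cannot go below
$N^{1/3}$, by Schmidt's theorem \cite{Sc}. Rotated lattices are good when the
directions of the edges are confined to a thin set \cite{BMPS}. The same lack of
explicit constructions on the sphere is stressed in \cite{ABD,Fe}, and there it was
recently overcome for the mean square cap discrepancy \cite{BMO}. To our knowledge,
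no closed formula was known to attain the exponent $1/4$ uniformly over all half-planes.

Our starting point is an idea of Akiyama \cite{Ak}. On the Fermat spiral with angle
$\alpha$, an annulus of bounded width at radius $\sqrt m$ carries a {\it window} of
about $\sqrt m$ consecutive multiples of $\alpha$. He reads off the geometry of the
spiral from the spacing of such windows, and hence from the Diophantine type of
$\alpha$. We put windows of $\sqrt N$ consecutive multiples in parallel strips, and
turn each window by its own amount, as one turns the rings of the random Diamond
ensemble \cite{BE}.

Write $\e(z)=e^{2\pi iz}$, let $\{z\}$ be the fractional part of $z$, and let $\|z\|$
be its distance from $\Z$. Fix an irrational $\alpha$, an integer $N\ge 16$ and a real
sequence $\theta$ of {\it shifts}. With $M=\lceil\sqrt N\rceil$, we study
$$
X_N(\alpha,\theta)=\Bigl\{\Bigl(\frac nN,\,y_n\Bigr)\ \Big|\ 0\le n<N\Bigr\},
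\qquad y_n=\bigl\{n\alpha+\theta(\lfloor n/M\rfloor)\bigr\}.
$$
For $\theta=0$ this is the usual Kronecker set, which has $\gg\sqrt N$ collinear
points by Dirichlet's theorem. No choice of shifts can make up for a very good
rational approximation of $\alpha$.

\begin{lem}
\label{Nec}
Let $N=M^2$ and let $q$ be a positive integer with $q\le M\le 1/\|q\alpha\|$. Then
$D(X_N(\alpha,\theta))\gg M/\sqrt q$ for every $\theta$.
\end{lem}

\begin{proof}
Let $a$ be the integer nearest to $q\alpha$. For $|\omega|\le 1/2$ put
$\xi=\alpha-(a+\omega/M)/q$ and $z_n=y_n-\xi n$. Then $|\xi|\le 3/(2qM)$ and
$$
\sum_{0\le n<qM}\e(qz_n)=\sum_{0\le i<M}\e(\omega i/M)\
\sum_{0\le J<q}\e\bigl(q\theta(J)+\omega J\bigr).
$$
The first factor has modulus at least $2M/\pi$, and the mean square of the second
over $\omega$ is $q$. So the product has modulus at least $2M\sqrt q/\pi$ for some
$\omega$. The function $\e(qz)$ has variation $2\pi q$ on $[0,1]$. By Koksma's
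inequality \cite[Chapter 2, Theorem 5.1]{KN} there is $b\in[0,1]$ such that
$$
\bigl|\mathrm{Card}\{0\le n<qM\ |\ \{z_n\}<b\}-bqM\bigr|\gg M/\sqrt q .
$$
The left side is the discrepancy of the region
$\{(x,y)\in[0,q/M)\times[0,1)\ |\ \{y-\xi Nx\}<b\}$. Here $y-\xi Nx$ ranges over an
interval of length at most $5/2$, so the region consists of at most four convex
polygons with at most six sides each.
\end{proof}

We now specify the shifts. Put
$$
m=\Bigl\lceil\sqrt{\log N/\log\log N}\,\Bigr\rceil,\qquad
\cL=\exp\sqrt{\log N\log\log N}=N^{o(1)},
$$
and let $p$ be the least prime larger than $M^{1/m}$. Write an integer $0\le J<p^m$
as $J=u_0+u_1p+\dots+u_{m-1}p^{m-1}$ with digits $0\le u_i<p$. Define
\begin{equation}
\label{Shift}
\theta(J)=\sum_{r=1}^{2m}\frac{t_r(J)}{p^r},\qquad
t_r(J)=\bigl(u_0^{r+1}+u_1^{r+1}+\dots+u_{m-1}^{r+1}\bigr)\bmod p,
\end{equation}
where the residue is taken in $\{0,1,\dots,p-1\}$. From here on $\theta$ is this
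sequence, and we write $X_N(\alpha)$ for $X_N(\alpha,\theta)$.

Recall that $\alpha$ has {\it irrationality exponent two} if
$q\|q\alpha\|\gg_\varepsilon q^{-\varepsilon}$ for every $\varepsilon>0$. This holds
for badly approximable numbers, for almost all numbers, and for all algebraic
irrationals by Roth's theorem. Our main result is

\begin{thm}
\label{Main}
For an irrational $\alpha$, the following conditions are equivalent.
\begin{enumerate}
\item $D(X_N(\alpha))\ll_{\alpha,\varepsilon} N^{1/4+\varepsilon}$ for every
$\varepsilon>0$.
\item For every $\varepsilon>0$ and every convex polygon $K\subset[0,1]^2$ with
sides of lengths $\ell_1,\dots,\ell_k$,
$$
D(X_N(\alpha);K)\ll_{\alpha,\varepsilon} N^{\varepsilon}
\sum_{i=1}^k\bigl(1+N^{1/4}\sqrt{\ell_i}\bigr).
$$
\item $\alpha$ has irrationality exponent two.
\end{enumerate}
\end{thm}

A triangle meets the square in a polygon with at most seven sides, so b) implies a).
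If c) fails, there is $\delta>0$ with $\|q\alpha\|\le q^{-1-\delta}$ for infinitely
many $q$. Then Lemma \ref{Nec} with $M=\lfloor q^{1+\delta}\rfloor$ gives
$D(X_N(\alpha))\gg N^{1/2-1/(4+4\delta)}$, and a) fails. It remains to show that c)
implies b), which we do in \S\ref{Disc} in a quantitative form. Put
$$
C=\min_{1\le h\le N}h\|h\alpha\|.
$$
The letter $c$ denotes an absolute constant, which may change from line to line.

\begin{thm}
\label{Qua}
For every convex polygon $K\subset[0,1]^2$ with sides of lengths
$\ell_1,\dots,\ell_k$ we have, with an absolute implied constant,
$$
D(X_N(\alpha);K)\ll\frac{\cL^{c}}{C}\sum_{i=1}^k\bigl(1+N^{1/4}\sqrt{\ell_i}\bigr).
$$
\end{thm}

For the golden mean $\phi=(\sqrt5-1)/2$ we have $C\ge1/3$, and therefore
$$
N^{1/4}\ll D(X_N(\phi))\ll N^{1/4}\exp\bigl(c\sqrt{\log N\log\log N}\bigr).
$$
Once the small prime $p=N^{o(1)}$ is known, each point of $X_N(\phi)$ is computed
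from its index to $O(\log N)$ digits in time polynomial in $\log N$. In \S\ref{Other}
we assemble affine copies of parts of these sets, with no random choice and no
search, to treat other measures.

\begin{thm}
\label{Ext}
For every $N\ge16$, the constructions of \S\ref{Other} give $N$-point sets $X$ with the
following properties.
\begin{enumerate}
\item If $\mu$ is uniform on a planar convex body, then $D(X)\ll N^{1/4}\cL^c$, with
constants independent of the body.
\item If $\mu$ has a positive $C^\infty$ density on a closed convex polygon and
$\varepsilon>0$ is given, then $D(X)\ll_{\mu,\varepsilon}N^{1/4+\varepsilon}$.
\item If $\mu$ is uniform on the sphere $S^2$ and $\varepsilon>0$ is given, then
$D(X;K)\ll_\varepsilon N^{1/4+\varepsilon}$ for every intersection $K$ of at most
three hemispheres.
\end{enumerate}
\end{thm}

Part a) gives explicit sets of optimal exponent for the disc segment problem. The
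exponent in c) is optimal by Bl\"umlinger's lower bound for slices \cite{Bl}. It
also makes the one-bit embedding of Bilyk and Lacey \cite{BL} explicit on $S^2$: the
proportion of the planes $z^\perp$, $z\in X$, which separate two given points
differs from their angle divided by $\pi$ by $O(N^{-3/4+\varepsilon})$. We do not
remove the factors $\cL^c$ and $N^\varepsilon$, and we prove nothing about discs or
spherical caps.

\section{Windows of an irrational rotation}

The three distance theorem says that a window of consecutive multiples of $\alpha$
cuts $\T=\R/\Z$ into arcs of at most three lengths. As in the study of uniform
discreteness in \cite{Ak}, we only need the smallest of them. Looking at our points
along a slanted line amounts to replacing $\alpha$ by a nearby number $\alpha-\xi$.
Windows of length up to about $|\xi|^{-1/2}$ remain well separated under this change.
We sum over such windows in the manner of Vinogradov.

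\begin{lem}
\label{Win}
Let $\xi\in\R$, $\beta=\alpha-\xi$ and $B\ge1$. Then
$$
\sum_{h=1}^N\frac1h\min\Bigl(B,\frac1{\|h\beta\|}\Bigr)
\ll\frac{(\log N)^2}{C}\bigl(1+B\sqrt{|\xi|}\bigr).
$$
\end{lem}

\begin{proof}
Note that $C\le1/2$. If $|\xi|>C/2$, the trivial bound $O(B\log N)$ suffices.
Otherwise put $Q=\lfloor\sqrt{C/(2|\xi|)}\rfloor\ge1$, with $Q=\infty$ if $\xi=0$.
For $1\le h\le\min(Q,N)$ we have
$$
\|h\beta\|\ge\frac Ch-h|\xi|\ge\frac C{2h}.
$$
Hence, for $H\le\min(Q,N)$, any $H+1$ consecutive multiples of $\beta$ are at mutual
distance at least $C/(2H)$ in $\T$.

If $H\le\min(Q,N)$, apply this to $0,\beta,\dots,H\beta$. The $j$-th point on either
side of $0$ is at distance at least $jC/(2H)$ from it, so
$$
\sum_{h=1}^H\frac1{\|h\beta\|}\ll\frac{H\log N}C .
$$
If $Q<H\le N$, split $\{1,\dots,H\}$ into at most $2H/Q$ windows of length at most
$Q$. In each window, the nearest point on each side of $0$ contributes at most $B$,
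and the others contribute $O(QC^{-1}\log N)$ in total. Since
$1/Q\ll\sqrt{|\xi|/C}$, we obtain in both cases
$$
\frac1H\sum_{h=1}^H\min\Bigl(B,\frac1{\|h\beta\|}\Bigr)
\ll\frac{\log N}C+B\sqrt{\frac{|\xi|}C}.
$$
Summation over dyadic ranges of $h$ proves the lemma.
\end{proof}

\section{Flatness of the shifts}

The shifts must show square root cancellation against every linear phase, for every
multiple $h\theta$ and on every interval, however short. We combine two familiar
devices. One is the factorization of sums over digits, as in Gelfond \cite{Ge}. The
other is the use of Weil's bound to produce pseudorandom sequences, as in Mauduit
and S\'ark\"ozy \cite{MS}. Weil's bound \cite[Theorem 5.38]{LN} states that
\begin{equation}
\label{Weil}
\Bigl|\sum_{u=0}^{p-1}\e(F(u)/p)\Bigr|\le(\deg F-1)\sqrt p
\end{equation}
for a polynomial $F$ over $\Z/p\Z$ with $1\le\deg F<p$.

By our choice of $p$ and Bertrand's postulate, $p^{2m}>N$ and $p\ll\cL^c$. Also
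$p>2m+1$ when $N$ is large. We may assume this, since Theorem \ref{Qua} is trivial
for bounded $N$. A {\it cylinder} is the set of integers in $[0,p^m)$ for which
certain digits, possibly none, take prescribed values. Proper cylinders are needed
only in \S\ref{Other}.

\begin{lem}
\label{Flat}
Let $\cC$ be a cylinder and let $I\subset[0,p^m)$ be an interval of $L$ integers. For
$1\le h\le N$ and $\omega\in\R$,
$$
\Bigl|\sum_{J\in I\cap\cC}\e\bigl(h\theta(J)+\omega J\bigr)\Bigr|\ll\cL^c\sqrt L .
$$
\end{lem}

\begin{proof}
For a real $\gamma$ and $t\in\{0,\dots,p-1\}$ we have
\begin{equation}
\label{Comp}
\e(\gamma t)=\sum_{w=0}^{p-1}c_w\e(wt/p),\qquad\sum_w|c_w|\le\Lambda:=c\log p,
\end{equation}
because $|c_w|\le\min\bigl(1,1/(2p\|\gamma-w/p\|)\bigr)$.

Write $h=p^ah'$ with $p\nmid h'$. Then $a<2m$, since $h<p^{2m}$. In the product
$$
\e(h\theta(J))=\prod_{r=1}^{2m}\e\bigl(ht_r(J)/p^r\bigr),
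$$
the factors with $r\le a$ equal $1$, and the factor with $r=a+1$ equals
$\e(h't_{a+1}(J)/p)$. Expand the remaining factors by (\ref{Comp}). Then
$\e(h\theta(J))$ becomes a linear combination, with coefficients of total modulus at
most $\Lambda^{2m}$, of functions
\begin{equation}
\label{Prod}
J\mapsto\prod_{i=0}^{m-1}\e(F(u_i)/p),\qquad
F(u)=h'u^{a+2}+\sum_{r=a+2}^{2m}w_ru^{r+1}.
\end{equation}
Each such $F$ has degree between $2$ and $2m+1$ modulo $p$, and this is not changed
by adding a linear term. So (\ref{Weil}) and (\ref{Comp}) give
$$
\Bigl|\sum_{u=0}^{p-1}\e\bigl(F(u)/p+\gamma u\bigr)\Bigr|\le2m\Lambda\sqrt p
\qquad(\gamma\in\R).
$$

Multiply a function (\ref{Prod}) by $\e(\omega J)=\prod_i\e(\omega p^iu_i)$ and sum
over those $J\in\cC$ which lie in a block $[bp^j,(b+1)p^j)$. If there are any, the sum
factors over the digits. A digit fixed by the block or by $\cC$ gives a factor of
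modulus $1$, and there are at most $j$ other digits. Thus the sum has modulus at most
$(2m\Lambda)^mp^{j/2}$.

The interval $I$ is a disjoint union of such blocks, with at most $2p$ of each length
$p^j\le L$. The sum in the lemma is therefore at most
$8p\,\Lambda^{2m}(2m\Lambda)^m\sqrt L$ in modulus. The logarithm of the factor in
front of $\sqrt L$ is $\log p+O(m\log\log N)=O(\log\cL)$.
\end{proof}

\section{Discrepancy of $X_N(\alpha)$}\label{Disc}

We first treat one edge. Put $\psi(z)=\{z\}-1/2$. The inequalities of Erd\H os--Tur\'an
and Koksma \cite[Chapter 2, Theorems 2.5 and 5.1]{KN} give, for any family of at most
$N$ real numbers $z_n$,
\begin{equation}
\label{ET}
\Bigl|\sum_n\psi(z_n)\Bigr|\ll1+\sum_{h=1}^N\frac1h\Bigl|\sum_n\e(hz_n)\Bigr|.
\end{equation}

\begin{lem}
\label{Edge}
Let $\cC$ be a cylinder, let $I\subset[0,N)$ be an interval of $W$ integers, and put
$I_\cC=\{n\in I\ |\ \lfloor n/M\rfloor\in\cC\}$. For all $\xi,\eta\in\R$,
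$$
\Bigl|\sum_{n\in I_\cC}\psi(y_n-\xi n-\eta)\Bigr|
\ll\frac{\cL^c}C\Bigl(1+\sqrt{W/M}+\sqrt{MW|\xi|}\Bigr).
$$
\end{lem}

\begin{proof}
Put $\beta=\alpha-\xi$ and $B=\min(M,W)$. For $n=JM+i$ with $0\le i<M$,
$$
\e\bigl(h(y_n-\xi n)\bigr)=\e(h\beta i)\,\e\bigl(h\theta(J)+hM\beta J\bigr).
$$
The interval $I$ consists of at most $W/M$ consecutive complete windows
$[JM,(J+1)M)$ and at most two incomplete ones. On each of them the sum over $i$ has
modulus at most $\min(B,1/\|h\beta\|)$. For the complete windows this sum does not
depend on $J$, and Lemma \ref{Flat} with $\omega=hM\beta$ applies to the sum over $J$.
Hence, for $1\le h\le N$,
$$
\Bigl|\sum_{n\in I_\cC}\e\bigl(h(y_n-\xi n)\bigr)\Bigr|
\ll\cL^c\bigl(1+\sqrt{W/M}\bigr)\min\Bigl(B,\frac1{\|h\beta\|}\Bigr).
$$
By (\ref{ET}) and Lemma \ref{Win}, the sum in the lemma is
$$
\ll\frac{\cL^c}C\bigl(1+\sqrt{W/M}\bigr)\bigl(1+B\sqrt{|\xi|}\bigr).
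$$
Finally, both $B$ and $B\sqrt{W/M}$ are at most $\sqrt{MW}$.
\end{proof}

The last step shows why the construction works in all directions. An edge of slope
$S\ge1$ may resonate with the rotation and suffer an error $\sqrt S$ in each strip.
But it meets only about $M/S$ strips, and square root cancellation among these leaves
$\sqrt S\sqrt{M/S}=\sqrt M$.

\begin{proof}[Proof of Theorem \ref{Qua}]
We prove slightly more. For a cylinder $\cC$, let $U_\cC$ be the union of the strips
$[JM/N,(J+1)M/N)\times\R$ with $J\in\cC$. We claim that
\begin{equation}
\label{Cyl}
\bigl|\mathrm{Card}(X_N(\alpha)\cap K\cap U_\cC)-N\,\mathrm{Area}(K\cap U_\cC)\bigr|
\ll\frac{\cL^c}C\sum_{i=1}^k\bigl(1+N^{1/4}\sqrt{\ell_i}\bigr).
\end{equation}
The theorem is the case where no digit is prescribed.

Let $[f_-(x),f_+(x)]$ be the vertical section of $K$ over $x$. Let $\sigma(x)$ be its
length, with $\sigma(x)=0$ if the section is empty. As $K$ is convex, $\sigma$ has
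total variation at most $2$. Comparing $\sigma(n/N)$ with the mean of $\sigma$ on
$[n/N,(n+1)/N)$, we get
$$
\sum_{\substack{0\le n<N\\ \lfloor n/M\rfloor\in\cC}}\sigma(n/N)
=N\,\mathrm{Area}(K\cap U_\cC)+O(1).
$$
For $0\le y<1$ and $0\le f_-\le f_+\le1$ we have the identity
$$
\mathbf 1_{[f_-,f_+)}(y)-(f_+-f_-)=\psi(y-f_+)-\psi(y-f_-).
$$
Apply it with $y=y_n$ and $f_\pm=f_\pm(n/N)$, and sum over $n$. Each non-vertical
side of $K$ yields one sum as in Lemma \ref{Edge}. If the side has length $\ell$, then
$W\le N\ell+1$ and $(W-1)|\xi|\le\ell$. For $W\le1$ the sum is bounded. For $W\ge2$
we have $W|\xi|\le2\ell$, and the lemma bounds the sum by
$O\bigl(C^{-1}\cL^c(1+N^{1/4}\sqrt\ell)\bigr)$.

It remains to count the points on the boundary of $K$. A vertical side contains at
most one. On any other side, their number is at most the jump of the corresponding
sum as a function of $\eta$. It obeys the same bound, because Lemma \ref{Edge} is
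uniform in $\eta$. This proves (\ref{Cyl}).
\end{proof}

Under condition c) of Theorem \ref{Main} we have
$C\gg_{\alpha,\varepsilon}N^{-\varepsilon}$. So the proof of Theorem \ref{Main} is
also complete.

\section{Convex bodies, densities and the sphere}\label{Other}

In this section $\alpha=\phi$.

\begin{proof}[Proof of a) of Theorem \ref{Ext}]
First let the body be a triangle. Fold the square along a diagonal and map the
result affinely onto the triangle. This map carries area to the uniform measure, and
the preimage of any triangle consists of two convex polygons with at most six sides.
So the image of $X_n(\phi)$ has triangle discrepancy $O(N^{1/4}\cL^c)$ for
$16\le n\le N$. For $n<16$ we place the points arbitrarily.

Now let $\Omega$ be a convex body of area $1$. A chord cuts it into two {\it caps},
which form the first generation. Given a cap with chord $AA'$, take a point $A''$ on
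its arc such that the caps on $AA''$ and $A''A'$ have equal area. They belong to the
next generation, and the rest of the cap is the triangle $AA''A'$. We stop at caps of
area less than $1/N$. Since the area is at least halved at each step, there are
$O(\log N)$ generations.

For a cap $S$ put $n(S)=\lfloor N\,\mathrm{Area}(S)\rfloor$. If $S$ splits into
$S',S''$ and a triangle $\Delta$, place $n(S)-n(S')-n(S'')\ge0$ points in $\Delta$ as
above. This number differs from $N\,\mathrm{Area}(\Delta)$ by at most $2$, and each
cap $S$ receives $n(S)$ points in all. Adding at most one point, we have $N$ points.

Let $T$ be a triangle. By squeezing $T$ between two nearby triangles, we may assume
that the lines of its sides pass through no vertex of the construction and do not
support $\Omega$. Such a line can meet a cap only by crossing its arc, so it meets
at most two caps of each generation. Call a cap {\it cut} if it meets one of the
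three lines. Then $\Omega$ is the union of $O(\log N)$ pieces of three kinds:
\begin{itemize}
\item triangles $\Delta$ of cut caps, each contributing $O(N^{1/4}\cL^c)$ to $D(X;T)$;
\item maximal uncut caps, which lie inside or outside $T$ and contribute at most $1$;
\item cut caps of area less than $1/N$, which also contribute at most $1$.
\end{itemize}
Adding these contributions proves a).
\end{proof}

\begin{proof}[Proof of b) and c) of Theorem \ref{Ext}]
Let $\rho$ be the density. Fix an integer $d>2/\varepsilon$, let $N$ be large, and put
$\delta=N^{-1/d}$. We write $N\mu$, up to a small error, as a sum of measures to which
(\ref{Cyl}) applies.

A square grid of mesh $\delta$ cuts the polygon into $O(N^{2/d})$ convex pieces, each
with a bounded number of sides. Take a piece $K$ and a point $z_0\in K$, and use the
coordinates $(s,t)=(z-z_0)/\delta\in[-1,1]^2$. Replace $\rho$ by its Taylor polynomial
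of degree $d$ at $z_0$. This changes the density by $O(1/N)$. For $i\le d$, the powers
$(s+jt)^i$ with $0\le j\le i$ span the forms of degree $i$. So the Taylor polynomial
equals $\sum_{j=0}^df_j(s+jt)$, where $f_j$ is a polynomial of degree at most $d$ with
constant term $\rho(z_0)/(d+1)$ and all other coefficients $O(\delta)$.

We treat each $j$ separately, in the coordinates
$$
x=\frac12+\frac{s+jt}{2(d+1)},\qquad y=\frac12+\frac t{2(d+1)}.
$$
Now $K\subset[0,1]^2$, and the measure to be approximated on $K$ is $Ng(x)\,dx\,dy$.
Here $g$ is a polynomial of degree at most $d$, whose constant term is of order
$\delta^2$ and whose other coefficients are $O(\delta^3)$. Replace $g$ on each interval
$[JM/N,(J+1)M/N)$, $0\le J<N/M$, by its mean $g_J$. For a convex subset of $K$ with
sections of length $\sigma(x)$, this changes the mass by
$$
N\sum_JO\bigl((M/N)^2\bigr)\operatorname{osc}_J\sigma=O(1),
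$$
where $\operatorname{osc}_J$ is the oscillation on the $J$-th interval.

The mean $g_J$ is a polynomial in $JM/N$ with coefficients of the same orders as
those of $g$. Substitute $JM/N=\sum_iu_ip^iM/N$ and expand. Every summand
$u_ip^iM/N$ lies in $[0,1]$. Thus $g_J$ is a constant of order $\delta^2$ plus at most
$dm^d$ terms of size $O(\delta^3)$, each depending on at most $d$ digits of $J$. Since
$m^d\delta\to0$, we can make all these terms nonnegative by adding to each a part of
the constant, which stays positive. Splitting each term according to the values of
its digits, we obtain
$$
g_J=\sum_\nu\lambda_\nu\mathbf 1_{\cC_\nu}(J),\qquad0<\lambda_\nu\le1,
$$
with at most $1+dm^dp^d=N^{o(1)}$ cylinders $\cC_\nu$.

For each $\nu$, take those points $(n/N,\,y_n/\lambda_\nu)$, $0\le n<N$, which lie in
$K\cap U_{\cC_\nu}$. Let $T$ be a triangle, and apply (\ref{Cyl}) to the image of
$T\cap K$ under $(x,y)\mapsto(x,\lambda_\nu y)$. The number of our points in $T$ is
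then
$$
N\lambda_\nu\,\mathrm{Area}(T\cap K\cap U_{\cC_\nu})+O(N^{1/4+o(1)}).
$$
Collect these points for all $\nu$, $j$ and $K$. Every triangle $T$ contains
$N\mu(T)+O(N^{1/4+2/d+o(1)})$ of them. Taking $T$ large, we see that their total number
is $N$ up to the same error. We add or delete that many points, and b) follows.

For c), project the sphere from its centre onto the faces of the cube $[-1,1]^3$. On
each face the uniform measure gets a density proportional to $(1+s^2+t^2)^{-3/2}$. An
intersection of at most three hemispheres meets each face in a convex polygon with at
most seven sides. Apply b) with $\lfloor N/6\rfloor$ points on each face, and add the
remaining points arbitrarily.
\end{proof}

\section{Open Questions}

Can the factor $\cL^c$ be replaced by a power of $\log N$? By the above proof, it
would be enough to find explicit shifts which satisfy Lemma \ref{Flat} with a
logarithmic loss. Independent random shifts do so.

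Is there a formula attaining the exponent $1/4$ for discs or spherical caps? A circle
crosses the strips at heights which are not linear in $J$, and the sum over $J$ then
no longer factors over the digits.

For half-spaces in $[0,1]^d$ the optimal exponent is $1/2-1/(2d)$, see \cite{Ma}.
Replacing strips by columns is natural, but for $d\ge3$ our balance between resonance
and cancellation fails for hyperplanes almost parallel to the columns. We do not know
an explicit set which attains this exponent.

\end{document}
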